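\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\bbA}{\mathbb A}\newcommand{\bbC}{\mathbb C}
\newcommand{\bbD}{\mathbb D}\newcommand{\bbG}{\mathbb G}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fg}{\mathfrak g}\newcommand{\fb}{\mathfrak b}
\newcommand{\fz}{\mathfrak z}
\newcommand{\dG}{\check G}\newcommand{\dB}{\check B}\newcommand{\dT}{\check T}
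\newcommand{\dg}{\check{\mathfrak g}}\newcommand{\db}{\check{\mathfrak b}}
\newcommand{\dn}{\check{\mathfrak n}}\newcommand{\dt}{\check{\mathfrak t}}
\newcommand{\Aut}{\on{Aut}}\newcommand{\Bun}{\on{Bun}}
\newcommand{\Op}{\on{Op}}\newcommand{\Whit}{\on{Whit}}
\newcommand{\Higgs}{\on{Higgs}}\newcommand{\Hitch}{\on{Hitch}}
\newcommand{\Spec}{\on{Spec}}\newcommand{\ad}{\on{ad}}
\newcommand{\Ind}{\on{Ind}}\newcommand{\QCoh}{\on{QCoh}}
\newcommand{\supp}{\on{supp}}\newcommand{\Sing}{\on{SS}}

\title[Uniqueness of wildly ramified Hecke eigensheaves]{An irreducible irregular connection has a unique Whittaker Hecke eigensheaf}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

We prove that an irreducible connection on a curve, with arbitrary irregular singularities, is the eigenvalue of exactly one irreducible Hecke eigensheaf of any Whittaker level that is deep enough for its slopes. The group is any simple group of adjoint type, and the curve has any genus. The eigensheaf is holonomic, and it is the D-module that the construction of Beilinson--Drinfeld (\cite{BD}) attaches to any oper form of the connection. For a sufficiently large level we also obtain the geometric Langlands equivalence over the formal neighborhood of the connection. See Theorems \ref{A} and \ref{B}.

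Zhu (\cite{Zhu}) identified the connections of \cite{FGr} and \cite{HNY} by comparing the Beilinson--Drinfeld module with an explicit one. His comparison needs uniqueness, which he had because the automorphic datum is rigid. For general deep level he left open even the non-vanishing of the module. Frenkel and Gaitsgory (\cite{FG1}) predicted that the construction does not depend on the oper form and accounts for all eigensheaves. Without ramification this is now known (\cite{FR,GLC}), and eigensheaves for regular singularities are treated in \cite{Fa}. We do not use the unramified theorem.

The argument has three steps. First, the Whittaker coefficient is exact and faithful on eigensheaves with nilpotent singular support, so the Beilinson--Drinfeld modules are irreducible. The plan here is that of F{\ae}rgeman--Raskin (\cite{FR}; see also \cite{NT}), but in the irregular case we need supports in characteristic $p$. Second, any two oper forms of an irreducible connection are joined by a chain of complete curves, along which the module cannot vary. Existence of oper forms is due to Arinkin (\cite{Ar}), and connectedness was known for classical groups (\cite{BKS}) and in the unramified case (\cite{GLC}). Third, an averaging functor like the one in \cite{Ga} shows that there are no other eigensheaves.

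\section{Recollection of \cite{BD} and statement of the results}

Let $G$ be a simple complex group of adjoint type, with Borel subgroup $B=TN$ and degrees $e_1,\dots,e_\ell$. Let $\fg=\bigoplus\fg_j$ be the grading by $\check\rho$, and let $f\in\fg_{-1}$ be principal nilpotent. The dual group $\dG$ is simply connected. Let $X$ be a smooth projective connected curve, $D=\sum_{x\in S}d_xx$ a non-zero effective divisor with support $S$, and $U=X\setminus S$. We assume $U\not\simeq\bbA^1$, which can be arranged by enlarging $S$. Put $\cL=\Omega_X(D)$. Our statements are algebraic, and we also use them over algebraic closures of function fields over $\bbC$. Subcategories of DG categories are generated under shifts and colimits, unless they are called thick.

Let $\cB$ be the stack of $G$-bundles on $X$ with a $B$-reduction along $D$ and an identification of the induced $T$-bundle with $\check\rho(\cL)|_D$. Thus $\cB=\Bun_\cG$ for an integral model $\cG$, whose local groups are those of \cite{Ra}. All stabilizers on $\cB$ are unipotent. The stack $\cB$ is good in the sense of \cite[\S1]{BD}. Indeed, it is smooth and representable over the stack for $D=S$. For the latter, the Hitchin base has the dimension of the stack and the nilpotent cone is isotropic, by the argument of \cite{Gi}.

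The sum of the residues of the simple root components is an additive character $\psi$ of $\prod_{x\in S}\cG(\cO_x)$. It defines a $\bbG_a$-torsor over $\cB$. Let $\Whit(D)$ be the DG category of $(\bbG_a,\exp)$-equivariant D-modules on this torsor. We call the objects of its heart simply D-modules on $\cB$. The corresponding twisted cotangent stack and Hitchin map are
\begin{gather*}
\Higgs=\{(P,\varphi):\ \varphi\in H^0(X,\fg_P\otimes\cL),\ \varphi|_D\in f+\fb\},\\
h:\Higgs\to\Hitch=\bigoplus_iH^0(X,\cL^{e_i}).
\end{gather*}
We have $\dim\Hitch=\dim\cB=:n$. Let $P_0\in\cB$ be induced from $\check\rho(\cL)$. The fiber of $\Higgs$ over $P_0$ is $f+\bigoplus_{j\ge0}\fg_j\otimes H^0(\cL^{j+1})$. The group $\Aut(P_0)$ acts freely on it with quotient $\Hitch$. This gives the Kostant section $\kappa:\Hitch\to\Higgs$. Near $\kappa$, the stack $\Higgs$ is a smooth symplectic space and $\kappa$ is Lagrangian. Let $\delta_!,\delta_*$ be the two extensions of the constant D-module on the point $P_0$. The \emph{Whittaker coefficient} is
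\[W(F)=R\on{Hom}(\delta_!,F)[n],\]
a shift of the fiber of $F$ at $P_0$.

For $V\in\on{Rep}(\dG^I)$, the Hecke functor gives a complex $H_VF$ on $\cB\times U^I$. We normalize it so that the trivial representation gives $F\boxtimes\cO$. For $|I|=1$, its fiber at $u\in U$ is $H_{V,u}F$. An \emph{eigensheaf} for a $\dG$-connection $\sigma$ on $U$ is a D-module $F$ with isomorphisms $H_VF\simeq F\boxtimes V_\sigma$, compatible with tensor products and with maps of the finite sets $I$. An \emph{eigencomplex} is the homotopy coherent analogue. We assume no finiteness for either.

An equivariant resolution of the Schubert variety of a coweight $\mu$ gives a stack $\cH_\mu$ with a smooth map $p$ and a projective map $q$ to $\cB\times U$. By the decomposition theorem, $\tilde H_\mu=q_*p^*$ is a direct sum of shifts of functors $H_V$, one of which is $H_{V_\mu}$.

\begin{lem}\label{ula}
If $F$ is coherent, the cohomology modules of $H_VF$ are coherent over $\cD_\cB\otimes\cO_{U^I}$. A D-module on $\cB\times U^I$ with this property has no non-zero subquotient supported over a proper closed subset of $U^I$. An isomorphism between two such modules over a dense open subset of $U^I$ extends uniquely.
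\end{lem}
\begin{proof}
The functor $\tilde H_\mu$ preserves coherence relative to $U$, and we iterate. A subquotient supported over a proper closed subset has, locally on $\cB$, a non-zero annihilator in $\cO(U^I)$. This ideal is stable under derivations, so it contains $1$. For the last claim, apply this to the sum of the two modules inside the direct image of their common restriction.
\end{proof}

Fix $\Omega_X^{1/2}$. It determines a square root $\omega^{1/2}$ of the canonical bundle of $\Bun_G$, and it lifts each $\dg$-oper $\chi$ to a $\dG$-connection $\sigma_\chi$. After the choice of a reference oper on $X$, a meromorphic oper is a tuple $(v_i)$ of rational $e_i$-differentials. Let $\lambda=\sum\lambda_jy_j$ be a divisor on $U$ with values in dominant weights of $G$. Let $\Op_D^\lambda=\Spec R_\lambda$ be the scheme of opers on $U\setminus\{y_j\}$ that have singularity of order $\le d_x$ at $x\in S$ and are monodromy-free of type $\lambda_j$ at $y_j$ (\cite[\S2.9]{FG1}). For $\chi\in\Op^\lambda_D$, the connection $\sigma_\chi$ extends to $U$.

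An \emph{evaluation bundle} on $\cB$ is one of the form $E=\bigotimes_j(\cE_j)_{P,y_j}$, where $y_j\in X$ and $\cE_j$ is a representation of $\cG$ on a vector bundle over $X$. Let $\cD(E)$ be the D-module induced from $E\otimes\omega^{-1/2}$. Since $\cB$ is good, derived induction gives the same object. Put $E_\lambda=\bigotimes(V_{\lambda_j})_{P,y_j}$ and $\cD_\lambda=\cD(E_\lambda)$. The fibers of $\cG$ at $S$ are unipotent, so every evaluation bundle is filtered by bundles $E_\lambda$.

\begin{thm}[\cite{BD}, \cite{FG2}, \cite{Zhu}]\label{BD}
The algebra $R_\lambda$ acts on $\cD_\lambda$ with the following properties.
\begin{enumerate}
\item The coefficients of $v_i$ act by operators of order $\le e_i$, whose symbols are the corresponding coefficients of $h$. The Laurent coefficients at $y_j$ act through the Feigin--Frenkel center on the Weyl module at $y_j$.
\item Over $U\setminus\{y_j\}$ there are $R_\lambda$-linear isomorphisms $H_V\cD_\lambda\simeq\cD_\lambda\otimes_{R_\lambda}V_{\rm univ}$ with the compatibilities of an eigensheaf. Here $V_{\rm univ}$ is attached to the universal oper.
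\end{enumerate}
\end{thm}

The action of functions on opers and the isomorphism (2) are constructed by localization at a variable point of $U\setminus\{y_j\}$. So they exist for every $\cD(E)$, functorially in $E$ and in families of points $y_j$. The action on $\cD_\lambda$ factors through $R_\lambda$ because of the known central supports of the module induced from $t^d\fg[[t]]$ (\cite[\S3.8]{BD}) and of the Weyl modules (\cite{FG2}).

For $\chi\in\Op^\lambda_D$ put $\Aut_\chi=\cD_\lambda\otimes^L_{R_\lambda}\bbC_\chi$.

\begin{thm}\label{A}
For every $\chi\in\Op_D^\lambda$, the complex $\Aut_\chi$ is a holonomic D-module, and $W(\Aut_\chi)\simeq\bbC$. It is an eigensheaf over all of $U$ with eigenvalue $\sigma_\chi$, and it is irreducible as an eigensheaf.
\end{thm}

A connection is \emph{irreducible} if it has no horizontal reduction to a proper parabolic subgroup. Call a connection on $U$ \emph{admissible} if its slope at each $x\in S$ is at most $d_x-1$.

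\begin{thm}\label{B}
Let $\sigma$ be an irreducible $\dG$-connection on $U$.
\begin{enumerate}
\item $\Whit(D)$ contains a non-zero eigensheaf for $\sigma$ if and only if $\sigma$ is admissible.
\item If $\sigma$ is admissible, then $\sigma\simeq\sigma_\chi$ for some $\lambda$ and $\chi\in\Op^\lambda_D$. The eigensheaf $\Aut_\sigma:=\Aut_\chi$ is independent of all choices up to isomorphism. Every eigensheaf for $\sigma$ has an ascending filtration with quotients $\Aut_\sigma$. In particular, $\Aut_\sigma$ is the only irreducible one.
\item Suppose that $\sigma$ has an oper form regular on $U$, which holds after shrinking $U$, and that the $d_x$ are large enough. Then $W$ is an equivalence from the DG category of eigencomplexes for $\sigma$ to $\on{Vect}$. The subcategory of $\Whit(D)$ that they generate is equivalent, compatibly with Hecke functors, to $\QCoh$ of the formal neighborhood of $\sigma$ in the stack of connections on $U$.
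\end{enumerate}
\end{thm}

\begin{rmk}
For these level structures with character, Theorem \ref{A} gives the non-vanishing conjectured in \cite{Zhu}, and holonomicity as well. We make no uniqueness claim for reducible $\sigma$, and we do not treat the form of the prediction of \cite{FG1} with full level structure.
\end{rmk}

\section{The Whittaker coefficient}

The group $\bbG_m$ acts on $\cB$ by changing the level structure through $\check\rho$. It fixes $P_0$, commutes with Hecke correspondences, and scales the generator $\partial$ of the $\bbG_a$-action. Let $\cD_\hbar$ be the Rees algebra of $\bbG_a$-invariant differential operators on the torsor, modulo $\hbar\partial=1$. It is $\bbG_m$-equivariant, and $\cD_\hbar/\hbar=\cO_{\Higgs}$. The induced action on $\Hitch$ is the usual contracting one.

A \emph{lattice} for a coherent D-module $F$ is a $\bbG_m$-equivariant, coherent, $\hbar$-flat $\cD_\hbar$-module $F_\hbar$ with fiber $F$ at $\hbar=1$. Lattices exist on quasi-compact invariant open substacks. The support $\Sing(F)\subset\Higgs$ of $F_0=F_\hbar/\hbar$ is independent of the lattice. Note that $\Sing(F)$ can be empty for $F\neq0$.

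Let $\cN$ be the Serre subcategory of coherent $F$ with $\Sing(F)\subset h^{-1}(0)$. Let $\Ind\cN$ consist of unions of objects of $\cN$, and $D^b_\cN$ of locally bounded complexes with cohomology in $\cN$. Hecke modifications preserve $h$. So, applying $q_*p^*$ to lattices, we see that $H_{V,u}$ preserves $D^b_\cN$. So does Verdier duality $\bbD$, where we identify $\psi$ with $-\psi$ by means of $-1\in\bbG_m$.

\begin{lem}\label{micro}
\begin{enumerate}
\item For a lattice $F_\hbar$ there is a complex $W_\hbar$ of graded $\bbC[\hbar]$-modules with fibers $W(F)$ at $\hbar=1$ and $L\kappa^*F_0$ at $\hbar=0$. The grading on each $H^iW_\hbar$ is bounded below.
\item For $F\in\cN$, the complex $W(F)$ is a finite-dimensional space in degree $0$. It is non-zero if and only if $\kappa(0)\in\Sing(F)$.
\item For $C\in D^b_\cN$ we have $\dim H^iW(\bbD C)=\dim H^{-i}W(C)$, and $\dim H^iW(H_{V,u}C)$ is independent of $u$.
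\end{enumerate}
\end{lem}
\begin{proof}
(1) Work on an invariant open substack in which $P_0$ is closed. The delta module has a lattice $\delta_\hbar$ with special fiber $\cO_\kappa$. Put $W_\hbar=R\on{Hom}(\delta_\hbar,F_\hbar)[n]$. To bound the grading, pull back to a minimal equivariant affine chart at $P_0$, and resolve $F_\hbar$ by free modules of finite rank. The fiber of $\cD_\hbar$ at the origin is a polynomial ring in $\hbar$ and in coordinates on $\bigoplus_{j\geq0}\fg_j\otimes H^0(\cL^{j+1})$, of degrees $j+1>0$. Descent along the unipotent group $\Aut(P_0)$ adds only finite-dimensional tensor factors in each cohomological degree.

(2) The completion of $\cD_\hbar$ at the smooth point $\kappa(0)$ is a formal Weyl algebra $\hat\cD$ in $n$ pairs of variables. We may choose commuting variables $x=(x_1,\dots,x_n)$ so that $\hat\delta=\hat\cD/\hat\cD x$. The $\hbar$-adic completion of $W_\hbar$ is the Koszul complex of $x$ on $\hat F$, as one checks modulo $\hbar$. Since $\kappa$ meets $h^{-1}(0)$ only at $\kappa(0)$, the module $\hat F$ is finite over $\bbC[[x,\hbar]]$. The module $\hat F[\hbar^{-1}]$ has a connection in $x$, so its Fitting ideals are stable under all $\partial/\partial x_i$. Hence it is projective, of some rank $m(F)$. As $\hat F$ has no $\hbar$-torsion, $m(F)>0$ exactly when $\hat F\ne0$. By (1), the modules $H^iW_\hbar$ are finitely generated. So $W(F)\simeq\bbC^{m(F)}$.

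(3) The number $m(F)$ is the multiplicity of $F_0$ along the germ of $h^{-1}(0)$ at $\kappa(0)$, which is smooth of dimension $n$. Thus $\hat F[\hbar^{-1}]$ is holonomic, and duality on such modules is exact and preserves multiplicity. For the last claim, apply (1) to $\tilde H_\mu C$ relative to $U$. The resulting modules $H^iW_\hbar$ are finitely generated over $\cO_U[\hbar]$. So $H^iW(H_VC)$ is an $\cO$-coherent D-module on $U$, hence a vector bundle.
\end{proof}

\begin{lem}\label{cons}
If $0\ne F\in\cN$, then $W(H_{V_1,u_1}\cdots H_{V_r,u_r}F)\neq0$ for some $V_j$ and $u_j\in U$.
\end{lem}
\begin{proof}
First, every $(P,\varphi)\in\Higgs$ is isomorphic to $\kappa(h(\varphi))$ away from finitely many points of $U$. Indeed, both Higgs fields are regular near $S$. Their generic isomorphisms form a torsor under a commutative group $J$ over $\bbC(X)$, which is connected because $G$ is adjoint. By Tsen's theorem, this torsor is trivial and $J$ satisfies weak approximation. By Kostant's theorem, there is an isomorphism over each $\cO_x$, $x\in S$, compatible with the level structures. We approximate these by a rational one.

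Choose an affine chart $Y\to\cB$ on which $F\ne0$. Spread everything out over a finitely generated subring of $\bbC$. By Noetherian induction, after localizing this ring, the preceding statement holds at all geometric points of $\Higgs\times_\cB Y$ in every characteristic, with a uniform bound on the number of points and on the relative positions. So only finitely many $\cH_\mu$ and a quasi-compact part of $\cB$ are involved. Let $k$ be the algebraic closure of the residue field of a general closed point. By generic freeness, $F_k\ne0$ on $Y$.

Over $k$, crystalline differential operators form an Azumaya algebra on the Frobenius twist of the cotangent bundle. For a map $\pi$ of smooth varieties, the transfer bimodule identifies inverse and direct images with pull-push along the cotangent correspondence (\cite[\S3]{BB}). We omit Frobenius twists. It follows that supports are compatible with smooth pullback. It also follows that if $\pi$ is projective, $M$ is coherent, and the set
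\begin{equation}\label{crit}
\{z\in\pi^{-1}(z'):\ d\pi_z^*\xi\in\supp M\}
\end{equation}
is finite and non-empty, then $(z',\xi)\in\supp\pi_*M$. Since $\partial^{\,\on{char}k}$ acts by $1$, the support of $F_k$ lies in $\Higgs_k$.

Take $(P,\varphi)\in\supp F_k$ over $Y$, and put $(P_0,\varphi')=\kappa(h(\varphi))$. These two are isomorphic away from distinct points $u_1,\dots,u_r$. Among the modifications of $(P_0,\varphi')$ at the $u_j$ that lie in $\supp F_k$, choose one whose relative position $(\mu_j)$ is minimal and at most that of $(P,\varphi)$. Consider \eqref{crit} for $\tilde H=\prod\tilde H_{\mu_j,u_j}$ at $(P_0,\varphi')$. An equality $p^*\varphi_1=q^*\varphi'$ of covectors forces $\varphi_1=\varphi'$ away from the $u_j$, because $p$ and $q$ commute with modifications at other points. Over the open Schubert cells the converse holds, since there the Hecke stack classifies torsors under an integral model.

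By minimality, \eqref{crit} is therefore a non-empty projective subset of the product of the open cells. The open cell of $\mu_j$ is affine over a partial flag variety. Our subset maps to flags whose parabolic subalgebra contains $\varphi'(u_j)$. This element is regular, so there are finitely many such flags. Hence \eqref{crit} is finite, and $\kappa(h(\varphi))\in\supp\tilde HF_k$.

Over $k$, a lattice is coherent over the center of $\cD_\hbar$. Its support in $\Higgs_k\times\bbA^1$ is closed and $\bbG_m$-stable. Contracting along $\kappa$, we see that $\kappa(0)$ lies in the singular support of some cohomology module of $\tilde HF_k$.

This last condition on $(u_j)$ is constructible in the configuration space over our finitely generated ring. To see this, apply $\tilde H$ to a lattice. Then stratify so that its cohomology modules, their $\hbar$-torsion, and the special fibers of their torsion-free quotients are flat. Only finitely many $(\mu_j)$ occur, and every general $k$ gives a solution. So there is a solution over $\bbC$. Now use Lemma \ref{micro}(2).
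\end{proof}

\begin{lem}\label{exact}
The functors $H_{V,u}$ and $H_V$ are t-exact on $\Ind\cN$, and the objects of $\cN$ are holonomic. Eigensheaves in $\Ind\cN$ with a given eigenvalue form an abelian category, on which $W$ is exact and faithful.
\end{lem}
\begin{proof}
Let $H=\prod H_{V_{\mu_j},u_j}$, with the $u_j$ distinct. Let $\Bun_N^\mu$ be the stack of $B$-bundles that induce $\check\rho(\cL)(-\sum\mu_ju_j)$. It maps to $\cB$, and the residue theorem trivializes the twisting over it. The geometric Casselman--Shalika formula (\cite{FGV}) is local at the $u_j$. Up to the convention $\mu\mapsto-w_0\mu$, it gives
\[W(HF)\simeq R\Gamma_{dR}(\Bun_N^\mu,F|_{\Bun_N^\mu})[\dim\Bun_N^\mu],\]
where the restriction is the derived $\cO$-module pullback. If $\langle\alpha,\sum\mu_j\rangle>\deg\cL$ for all simple roots $\alpha$, then $\Bun^\mu_N$ is an affine space, so $WH$ is right t-exact.

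For arbitrary $H$ and $C\in D^b_\cN$, the complex $W(HC)$ is a summand of $W(H_{V^*,u}H_{V,u}HC)$. Take $V$ irreducible with large highest weight, and separate the two new points by Lemma \ref{micro}(3). We conclude that every $WH$ is right t-exact on $D^b_\cN$. Since $H$ commutes with $\bbD$, Lemma \ref{micro}(3) shows that $WH$ is t-exact.

Let $F\in\cN$ and $i\ne0$. Then all the functors $WH$ kill $H^i(H_{V,u}F)$ and $H^i(\bbD F)$. These modules vanish by Lemma \ref{cons}. By generic freeness and Lemma \ref{ula}, we get $H^i(H_VF)=0$ as well. For an eigensheaf, $W(HF)$ is a sum of copies of $W(F)$, so faithfulness follows from Lemma \ref{cons}.
\end{proof}

\begin{lem}\label{rank}
$W(\cD_\lambda)$ is a free $R_\lambda$-module of rank one, placed in degree $0$.
\end{lem}
\begin{proof}
Put $V_\lambda=\bigotimes V_{\lambda_j}$. Apply Lemma \ref{micro}(1) to the order filtration. We find that $W(\cD_\lambda)$ lies in degree $0$ and has a filtration, bounded below, with associated graded $\cO(\Hitch)\otimes V_\lambda$. Choose linear projections $H^0(\cL^{e_i}(e_i\sum y_j))\to H^0(\cL^{e_i})$. They define a map $\Op^\lambda_D\to\Hitch$. By Theorem \ref{BD}(1), $W(\cD_\lambda)$ is free of rank $\dim V_\lambda$ over $\cO(\Hitch)$.

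We use \cite[Theorem B]{FFR}. It says that $V_{\lambda_j}$ is cyclic over the quantum shift of argument algebra $\mathcal A_f$, with annihilator given by the no-monodromy equations for opers whose $v_i$ are purely polar. In particular, these equations define an algebra of dimension $\dim V_{\lambda_j}$.

For $1\le k\le e_i$, give degree $e_i-k$ to the coefficient of $t^{-k}$ in $v_i$ at $y_j$. On $V_{\lambda_j}$, inside the Weyl module, it acts through products of at most $e_i-k$ negative modes. The longest products involve only $\fg t^{-1}$. So it has order $\le e_i-k$ on $\cD_\lambda$, and its symbol is obtained by evaluating these modes on $\varphi(y_j)$. At $\kappa(0)$ we have $\varphi(y_j)=f$, and these symbols are the generators of $\mathcal A_f$. By the graded Nakayama lemma, there is a surjection $R_\lambda\to W(\cD_\lambda)$.

On a fiber of $\Op^\lambda_D\to\Hitch$, the polar coefficients are coordinates. The regular Taylor coefficients of $v_i$ are affine functions of its polar coefficients, so they have degree $<e_i$. The no-monodromy equations are homogeneous when the coefficient of $t^m$ in $v_i$ has weight $e_i+m$. Their leading terms on the fiber are therefore the equations for purely polar opers. So the fiber has length at most $\dim V_\lambda$. Our surjection is thus bijective on all fibers over $\Hitch$. As its target is flat, it is bijective.
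\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The cohomology modules of $\Aut_\chi$ are subquotients of finite sums of copies of $\cD_\lambda$, and $R_\lambda$ acts on them through $\chi$. By Theorem \ref{BD}(1), they lie in $\cN$. By Theorem \ref{BD}(2) and Lemma \ref{exact}, they are eigensheaves over $U\setminus\{y_j\}$. By Lemma \ref{ula}, they are eigensheaves over $U$. Lemma \ref{rank} gives $W(\Aut_\chi)\simeq\bbC$. Everything now follows from Lemma \ref{exact}.
\end{proof}

\section{Independence of the oper form}

Let $K=\bbC(X)$, and let $\eta$ be the square of a non-zero rational section of $\Omega^{1/2}_X$. Write $\check f=\sum\check f_i$ and $\rho$ for the analogues of $f$ and $\check\rho$ in $\dG$. An \emph{oper structure} on $A\in\dg\otimes\Omega_K$ is a point $b=g\dB\in(\dG/\dB)(K)$, where $g\in\dG(K)$ and
\[g^{-1}\cdot(d+A)\in d+(\check f+\db(K))\eta.\]
Equivalently, the second fundamental form $\nabla b$ has only simple root components $a_i\eta$, and $(a_i)$ is an element of $\dT_{\rm ad}(K)$ that lifts to $\dT(K)$. The lifting condition is not imposed in \cite{Ar,BKS}. An oper structure gives an oper $\chi_b$ and an isomorphism $\sigma_{\chi_b}\simeq(d+A)$, defined up to the center.

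Embed $\dG/\dB$ in a projective space $\bbP(V)$. For a finite-dimensional subspace $\Lambda\subset K$, the points of $\bbP(V\otimes\Lambda)$ that lie in $(\dG/\dB)(K)$ form a projective variety $Q_\Lambda$. We enlarge $\Lambda$ when needed. Suppose that an oper structure $(A,b)$ specializes to $(A',b')$, with $A'$ irreducible. No $a_i$ specializes to zero, for otherwise a parabolic reduction would be horizontal. A lift of $(a_i)$ then specializes too. So $b'$ is an oper structure.

Call two oper structures on an irreducible $A$ \emph{linked} if they are joined by a chain of complete irreducible curves in $Q_\Lambda$ whose geometric generic points are oper structures on $A$. Two representatives of the same $b$ are joined by a line.

\begin{prop}\label{conn}
An irreducible connection $A_0$ has an oper structure, and any two of its oper structures are linked.
\end{prop}

The proof uses simple connectedness of a space of connections, as does the last paper of \cite{GLC}. The next lemma plays the role of attaching teeth to a rational curve.

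\begin{lem}\label{teeth}
Let $M$ be a smooth variety of irreducible connections with poles in a finite set $S'$. Assume that the formal types are constant: over each complete local ring $\hat O$ of $M$ and for each $x\in S'$, the family is $\dG(\hat O[[t_x]])$-equivalent to a constant one. Let $O$ be a power series ring, and let $\Spec O\to M\times Q_\Lambda$ be a family of oper structures. Then this family extends along a surjection $O'\to O$ of power series rings, so that $\Spec O'\to M$ is formally smooth.
\end{lem}
\begin{proof}
Near the generic point of the closed fiber of $X_O$, the lifts of $(a_i)$ form a torsor under the center. It is trivial on the geometric generic fiber. So it comes from $\Spec O$ and is trivial, and we have a family of opers. Choose a large even relative divisor $\Sigma\supset S'$ that bounds its singularities, and put $\cL_\Sigma=\Omega_X(\Sigma)$. We get a $\dG$-bundle $P$ on $X_O$, trivialized away from $\Sigma$. Its connection takes values in $\cL_\Sigma$, the reduction $b$ is defined everywhere, and the $a_i$ vanish nowhere.

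Let $O_1$ be the completed local ring of $\Spec O\times M$ at the closed point of the graph. It carries two families of connections $A,A'$, which agree on the graph. At each $x\in X$ they are related by an element of $\dG(O_1[[t_x]])$ equal to $1$ on the graph. This holds by assumption if $x\in S'$, and otherwise because both are formally trivial. Reglue $P$ along $\Sigma$ by these elements. This extends $P$ to a bundle on $X_{O_1}$ with an $\cL_\Sigma$-valued connection, generically equal to $d+A'$.

Choose $z\in X$ away from $\Sigma$. Trivialize the bundle horizontally near $z$, so that $b(z)=\dB$ over $O$. Let $e$ be the order of the center of $\dG$. Modify the bundle at $z$ by the cocharacter $em\rho$, in the direction that keeps $b$ a regular reduction. The connection acquires a simple pole. The piece of height $-j$ in $(\dg/\db)_b$ becomes $\dg_{-j}\otimes\cL_\Sigma^{-j}(emjz)$. We now have $a_i=1_zu_i^e$, where $1_z$ and $u_i$ are the canonical sections of $\cO(z)$ and $\cO(mz)$.

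Consider deformations $(b',u'_i)$ of $(b,u_i)$ over $O_1$. Here $u_i'$ is a section of the unique deformation of $\cO(mz)$ that remains an $e$-th root of the line bundle given by $b'$. Impose the equation
\[\nabla b'=1_z\sum_i(u_i')^e\check f_i.\]
Its solutions are oper structures on $A'$, and $(b,u_i)$ is a solution over $O$. So it suffices to show that, for $m\gg0$, the formal scheme of solutions is smooth over $O_1$.

The linearization at the closed point is a two-term complex of sheaves
\[C_m=[\mathcal X_m\to(\dg/\db)_b\otimes\cL_\Sigma(z)],\]
where $\mathcal X_m$ is an extension of $(\dg/\db)_b$ by $\cO(mz)^\ell$. For $m\gg0$, neither term has $H^1$. It remains to prove that $\mathbb H^1(X,C_m)=0$.

Away from $z$, the complex is $\nabla:(\dg/\dn)_b\to(\dg/\db)_b\otimes\cL_\Sigma$. The leading term of $\nabla$ for the height filtration is $\ad\check f$, which is surjective. Hence $\nabla$ is surjective on sections over $X\setminus z$, and also over the punctured disc at $z$.

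On the disc at $z$, write $b=\nu(t)\dB$ with $\nu\in\check N^-[[t]]$. In the gauge given by $\nu$, we have $\nabla=d+f'dt$, where $f'\in\dg_{-1}[[t]]$ is principal. The complex becomes
\[t^{-m}\dt[[t]]\oplus\bigoplus_{j>0}t^{-emj}\dg_{-j}[[t]]\longrightarrow\bigoplus_{j>0}t^{-emj-1}\dg_{-j}[[t]]dt,\]
with differential $(x_0,x_-)\mapsto[f',x_0]dt+\nabla x_-$. Without the first summand, it is quasi-isomorphic to the de Rham complex of $\dn^-(\!(t)\!)$, as one checks on the graded pieces for the height. The latter complex has finite-dimensional $H^1$, and we have just seen that $\dt(\!(t)\!)$ maps onto it. So the local differential is surjective for $m\gg0$.

It follows that the maps $\mathbb H^1(C_m)\to\mathbb H^1(C_{m+1})$ of finite-dimensional spaces are eventually surjective. Their colimit is $\mathbb H^1(X\setminus z,C_m)=0$. So the spaces eventually vanish.
\end{proof}

Let $S'\subset X$ be finite, let $r\geq2$, and put $\mathbf A=H^0(X,\dg\otimes\Omega_X(rS'))$. The invariants of the polar parts $t_x^rA/dt_x$ define a map
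\[\chi_{\rm pol}:\mathbf A\to\fz=\prod_{x\in S'}(\dg/\!/\dG)(\bbC[t_x]/t_x^r).\]

\begin{lem}\label{polar}
Assume $|S'|\ge(\dim\dg+2)\dim\dg$. Then $\chi_{\rm pol}$ is flat, with reduced Cohen--Macaulay fibers. Its geometric generic fiber $\mathbf A_c$ is irreducible and normal, and consists of irreducible connections. It has a smooth, simply connected, dense open subset $\mathbf A_c^\circ$ on which the formal types are constant.
\end{lem}
\begin{proof}
Put $\mathbf J=\prod_x\dg[t_x]/t_x^r$. By \cite{EF}, the map $\mathbf J\to\fz$ is flat with reduced irreducible fibers. The space $\mathbf A$ is a vector bundle over the kernel of the sum of residues $\mathbf J\to\dg$.

Let $\mathbf J^\circ$ be the open set where the regular elements among the leading terms have no common centralizer in $\dg$. Any $\dim\dg$ general elements of given regular orbits have this property. Splitting $S'$ into blocks, we see that the complement of $\mathbf J^\circ$ has codimension at least $\dim\dg+2$ in every fiber over $\fz$.

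Conjugation by $\exp(t_x^{r-1}\xi)$ translates the residue at $x$ by the bracket of $\xi$ with the leading term. On $\mathbf J^\circ$, these translations change the sum of the residues arbitrarily. So in each fiber, $\mathbf J^\circ$ is locally the product of $\dg$ with its part of total residue zero. This gives flatness and the stated properties of the fibers, apart from the last two sentences' claims about connections and $\pi_1$.

The generic fiber of $\mathbf J$ is a product of affine bundles over $\dG/\dT$. It stays simply connected when we pass to $\mathbf J^\circ$. This open set and its part of total residue zero are affine bundles over the same quotient by the translations. So we may take for $\mathbf A_c^\circ$ the preimage of $\mathbf J^\circ$.

On $\mathbf A_c$ the leading terms are regular semisimple. At each $x$, the connection is therefore formally equivalent, in families, to a $\dt$-valued polar part determined by $c$. The degree of a horizontal parabolic reduction would give an integral linear relation among the residues of these polar parts. This is impossible for generic $c$.
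\end{proof}

\begin{proof}[Proof of Proposition \ref{conn}]
\emph{Step 1.} Consider the linkage classes at the geometric generic point of $\mathbf A_c$. We claim that the absolute Galois group of the function field of $\mathbf A_c$ fixes each of them.

The stabilizer of a class is open, so it defines a finite normal cover $Z\to\mathbf A^\circ_c$. Take the closure in $\mathbf A_c^\circ\times Q_\Lambda$ of a point of the class, and resolve its singularities. We obtain a smooth variety $\Gamma$ with a proper surjection onto $Z$. Apply Lemma \ref{teeth} to the complete local ring $O$ of any point of $\Gamma$.

Let $\Gamma'$ be the Zariski closure of the family over $O'$. It is irreducible and contains the family over $O$. Each geometric component of its generic fiber over $\mathbf A_c^\circ$ lies in a single linkage class, and these classes are Galois conjugate. So the normalization of $\Gamma'$ maps to $Z$. Hence the formally smooth map $\Spec O'\to\mathbf A_c^\circ$ factors through $Z$, compatibly with $\Spec O\to Z$. Thus $Z\to\mathbf A_c^\circ$ has surjective differential at every smooth point of $Z$. By purity it is \'etale, so it is trivial. This proves the claim.

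\emph{Step 2.} Let $A_0=g_i\cdot(d+(\check f+\beta_i)\eta)-d$, for $i=0,1$, be two oper structures $b_0,b_1$. The group $\dG(K)$ is generated by root subgroups, so there is $g(s)\in\dG(K[s])$ with $g(i)=g_i$. Choose $S'$ as in Lemma \ref{polar}. Let it contain the poles of all these data, the zeros of $\eta$, and one further point $x_0$ which is neither. Let $r$ be large and even. Consider the pairs $(A,g(s)\dB)$ with $s$ general and
\begin{gather*}
d+A=g(s)\cdot\bigl(d+(u^2\check f+\beta)\eta\bigr),\qquad A\in\mathbf A,\\
0\neq u\in H^0(\cO(\tfrac r2x_0)),\qquad\beta\in\db(K).
\end{gather*}
These are oper structures, since $2\rho$ is a cocharacter of $\dT$. For fixed $s$ and $u$, the allowed $\beta$ form the vector space $H^0(\db_b\otimes\Omega_X(rS'))$, where $b=g(s)\dB$. So the closure $\Gamma_0$ of this family is irreducible.

Taking $u=1$ and $\beta=(1-s)\beta_0+s\beta_1$ gives a curve in $\Gamma_0$ that joins $(A_0,b_0)$ to $(A_0,b_1)$. Its connections have poles of order at most $r/2$, so it lies in $\chi_{\rm pol}^{-1}(0)$.

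The family $\Gamma_0$ dominates $\fz$. Indeed, fix general $s$ and $u$, and split $\db_b$ near $S'$. There is $r_0$, independent of $r$, with the following property. Keeping the off-diagonal part of $A$ of pole order $\le r_0$ on $S'\setminus x_0$, we can prescribe the polar $\dn$-part of $\beta$ at $x_0$ and all its polar $\dt$-parts, subject only to the residue theorem for the latter. Suppose $r\ge2r_0$ and the leading terms are regular. Then the invariants at $x\ne x_0$ are those of the diagonal part, so they can be chosen generically. At $x_0$, the coefficient of $\check f$ has a pole of order exactly $r$. By Kostant's theorem, any invariants can be reached there, with any $\dt$-part.

The leading terms of a general member of $\Gamma_0$ at $S'\setminus x_0$ are general elements of Borel subalgebras. So such a member lies over $\mathbf J^\circ$. Apply Lemma \ref{teeth} at a general point of the geometric generic fiber of $\Gamma_0\to\fz$, and take the Zariski closure. We obtain an irreducible $\Gamma\subset\mathbf A\times Q_\Lambda$ that dominates $\mathbf A$, consists generically of oper structures, and contains the family $\Gamma_0$.

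Since $\Gamma$ is proper over $\mathbf A$, it has a point over every irreducible $A\in\mathbf A$. The same construction with $g(s)=1$ needs no given oper structure. This proves existence.

\emph{Step 3.} By Step 1, there is a finite normal cover $\fz'\to\fz$ with the following property. The finitely many classes that meet the geometric generic fiber of $\Gamma\to\mathbf A$ are fixed by the Galois group of the function field of $\mathbf A'=\mathbf A\times_\fz\fz'$. By Lemma \ref{polar} and Serre's criterion, $\mathbf A'$ is normal and irreducible.

Let $\Gamma'$ be a component of $\Gamma\times_\fz\fz'$ that surjects onto $\Gamma$. The curve of Step 2 lifts to $\Gamma'$, over a single point $0'\in\fz'$. So both $b_0$ and $b_1$ occur in the fiber of $\Gamma'$ over $(A_0,0')$.

The geometric components of the generic fiber of $\Gamma'\to\mathbf A'$ are Galois conjugate, so they lie in one class. Add linking chains between them, and the conjugates of these chains. This gives a geometrically connected projective variety over $\bbC(\mathbf A')$. By Zariski's connectedness theorem, its closure in $\mathbf A'\times Q_\Lambda$ has connected fibers. The fiber over $(A_0,0')$ consists of oper structures and contains $b_0$ and $b_1$.
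\end{proof}

Now let $\sigma$ be irreducible and admissible. An oper has singularity of order $\le d$ exactly when its connection has slope $\le d-1$ (\cite{CK}). An oper with regular connection is monodromy-free of some type (\cite[\S2.9]{FG1}). Hence each oper structure $b$ on $\sigma$ has $\chi_b\in\Op^\lambda_D$ for some $\lambda$. The lifting condition says that $\lambda$ takes values in weights of $G$. So $b$ defines an eigensheaf $\Aut_b$ for $\sigma$. The central ambiguity does not change its isomorphism class, because it can be undone by scalars on the components of $\cB$.

\begin{lem}\label{indep}
The isomorphism class of the eigensheaf $\Aut_b$ is independent of $b$.
\end{lem}
\begin{proof}
By Proposition \ref{conn}, it suffices to treat a family $b_s$ over a smooth projective connected curve $Y$. Put $L=\bbC(Y)$. After a finite cover, the generic oper $\chi_L$ and its isomorphism with $\sigma$ are defined over $L$. We may also assume that its singularities in $U$ are given by maps $y_j:Y\to X$, with types $\lambda_j$. The oper and the isomorphism are regular in codimension one on the complement of the graphs of the $y_j$ in $U\times Y$. So they are regular on that complement.

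Let $E$ be the family of evaluation bundles given by the $V_{\lambda_j}$ at $y_j(s)$. The points may collide or meet $S$. Let $R$ be the $\cO_Y$-algebra of endomorphisms of $\cD(E)$ generated by the functions on opers. It is torsion-free, with generic fiber $R_\lambda$ by Lemma \ref{rank}. It is finitely generated, since the poles along the graphs and along $S$ are bounded. Our family defines a map $R\to\cO_Y$.

The cohomology modules of $\cD(E)\otimes^L_R\cO_Y$ are coherent over $\cD_\cB\otimes\cO_Y$. They have lattices with special fiber supported on $h^{-1}(0)\times Y$. Since $Y$ is projective, their direct images to $\cB$, twisted by any line bundle on $Y$, lie in $\cN$. So their sections over affine subsets of $Y$ lie in $\Ind\cN$, where the Hecke functors are exact.

Let $\cM$ be the torsion-free quotient of $\cD(E)\otimes_R\cO_Y$. It is a subsheaf of its generic fiber $\Aut_{\chi_L}$, which we regard as an eigensheaf for $\sigma$ over $\bbC$. Compare the subsheaves $H_V\cM$ and $\cM\boxtimes V_\sigma$ of $\Aut_{\chi_L}\boxtimes V_\sigma$. They agree away from the graphs, by Theorem \ref{BD}(2). They also agree over the generic point of $Y$. Hence, locally on $\cB$, they agree away from finitely many points of $U\times Y$. By the argument of Lemma \ref{ula}, they agree everywhere.

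So, for a large divisor $\Delta$, the module $\Gamma(Y,\cM(\Delta))$ is a non-zero sub-eigensheaf of $\Aut_{\chi_L}$ that lies in $\cN$. Its Whittaker coefficient is finite-dimensional, so it contains an irreducible eigensheaf $F$. By Theorem \ref{A}, the map $F\otimes_\bbC L\to\Aut_{\chi_L}$ is an isomorphism. Sub-eigensheaves of $F\otimes L$ correspond to subspaces of $L$. Hence $\cM=F\otimes\mathcal I$ for a line bundle $\mathcal I$ on $Y$.

For each $s\in Y$, we therefore have a surjection $\cD(E_s)\to\cM_s\simeq F$, and functions on opers act on the target through $\chi_{b_s}$. It is compatible with the Hecke isomorphisms over a dense open subset of $U$. Filter $E_s$ by bundles $E_{\lambda'}$, and take the first step with non-zero image. This gives a non-zero map of eigensheaves $\Aut_{b_s}\to F$. Both are irreducible, so it is an isomorphism.
\end{proof}

We write $\Aut_\sigma$ for this eigensheaf. The finite group of automorphisms of $\sigma$ permutes the oper structures. So twisting by an automorphism of $\sigma$ does not change $\Aut_\sigma$.

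\section{Uniqueness}

We first show that the Beilinson--Drinfeld modules generate $\Whit(D)$ locally on $\cB$. The corresponding statement for unramified localization is proved in the second paper of \cite{GLC}.

\begin{lem}\label{gen}
Let $j:\cB'\to\cB$ be a quasi-compact open substack. The image of $j_*$ lies in the subcategory generated by the modules $\Aut_\chi$, where $\lambda$ and $\chi\in\Op_D^\lambda$ are defined over algebraic closures of function fields.
\end{lem}
\begin{proof}
Let $\pi:Y\to\cB'$ be a smooth cover with $Y$ affine. Since $\cB'$ has finite cohomological dimension, $\cO_{\cB'}$ is a retract of a finite part of the \v Cech complex of $\pi$. So $\pi_*\cO_Y$ generates $\QCoh(\cB')$, and it suffices to treat the module induced from $j_*\pi_*\cO_Y$.

The derived fiber of $j_*\pi_*\cO_Y$ at $P$ is the algebra of functions on the derived scheme of sections of $\on{Isom}(P_y,P)\to X$, for varying $y\in Y$. Resolve the algebra of functions on the universal $\cG$-torsor over $X\times Y$ by a semi-free commutative algebra. Its generators can be taken to be representations $\cE_i$ of $\cG$ on vector bundles over $X$. Passing to functions on sections takes $\on{Sym}\cE$ to $\on{Sym}R\Gamma(X,\cE\otimes\Omega_X)$. So $j_*\pi_*\cO_Y$ has an exhaustive filtration whose quotients are summands of sums of shifts of the complexes
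\[P\mapsto R\Gamma\bigl(X^k,(\cE_{i_1,P}\otimes\Omega_X)\boxtimes\dots\boxtimes(\cE_{i_k,P}\otimes\Omega_X)\bigr).\]
Residue fields generate $\QCoh(X^k)$. So these complexes lie in the subcategory generated by evaluation bundles over fields, and hence in the one generated by the $E_\lambda$. Finally, residue fields generate $\QCoh(\Op^\lambda_D)$, so $\cD_\lambda$ lies in the subcategory generated by the $\Aut_\chi$.
\end{proof}

Let $\cC\subset\Whit(D)$ be generated by all eigencomplexes. The Hecke functors on $\cC$ are lisse along $U^I$. By the spectral decomposition theorem of \cite[\S8]{AGKRRV}, the category $\QCoh(\on{LocSys}^{\rm restr}_{\dG}(U))$ therefore acts on $\cC$. That theorem is Tannakian and does not require the curve to be proper. Accordingly, $\cC=\bigoplus\cC_\sigma$, indexed by the semisimple connections.

For irreducible $\sigma$, the corresponding component is the formal neighborhood
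\[\cZ=\on{Spf}\hat R/\Aut(\sigma).\]
Here $\Aut(\sigma)$ is finite, and $\on{Spf}\hat R$ is smooth with tangent space $H^1(U,\ad\sigma)$. The point $i:\on{pt}\to\cZ$ gives adjoint functors $(i^*,i_*)$ between $\cC_\sigma$ and the category $\on{Eig}_\sigma$ of eigencomplexes. Both are conservative, and the image of each generates. The Koszul resolution of $i_*\cO$ shows two further things:
\begin{itemize}
\item $i_*i^*$ is built by cones and retracts from finitely many functors $H_{V,u}$;
\item $i^*i_*F$ is a finite extension of shifts of the twists of $F$ by $\Aut(\sigma)$.
\end{itemize}

Fix an irreducible $\sigma$. Let $\Xi$ be the set of admissible $\sigma'$ with $\ad\sigma'\simeq\ad\sigma$ as vector bundles with connection. Such a $\sigma'$ has reductive Galois group and no infinitesimal automorphisms, so it is irreducible. Its adjoint form is given by a homomorphism from the reductive Galois group of $\ad\sigma$ to $\dG_{\rm ad}$, with prescribed adjoint representation. These homomorphisms form finitely many conjugacy classes, which do not change under field extension. The same holds for the lifts to $\dG$. So $\Xi$ is finite and does not change under field extension. Let $\cT\subset\cC$ be generated by the $\Aut_{\sigma'}$, for $\sigma'\in\Xi$.

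\begin{lem}\label{avg}
There are a continuous functor $\Phi:\Whit(D)\to\cT$ and a quasi-compact open $\cB_1\subset\cB$ with the following properties. Every $\Phi F$ is a $*$-extension from $\cB_1$. On eigencomplexes for $\sigma$ or for $\sigma'\in\Xi$, the functor $\Phi$ is the tensor product with a non-zero finite-dimensional graded vector space.
\end{lem}
\begin{proof}
Let $\tau$ be an irreducible summand of $\ad\sigma$, of multiplicity $m$. Admissible connections have bounded slopes. So there is $a\geq0$ such that the Euler characteristic of $\ad\sigma'\otimes\tau^*$ on $U$ is at least $-a$ for all admissible $\sigma'$. Put $k=m(m+a)$. Let $\Phi_\tau F$ be the summand of
\[R\Gamma_{dR}\bigl(U^k,H_{\dg^{\boxtimes k}}F\otimes(\tau^*)^{\boxtimes k}\bigr)[k]\]
cut out by the Young symmetrizer of the rectangle with $m+a$ rows and $m$ columns.

On an eigencomplex for $\sigma'$, this functor is the tensor product with the corresponding Schur functor of $R\Gamma_{dR}(U,\ad\sigma'\otimes\tau^*)[1]$. The latter is a super vector space of dimension $(h^1|h^0)$. Its Schur functor vanishes exactly when $h^1<m+a$ and $h^0<m$. For admissible $\sigma'$ we have $h^1\le h^0+a$, so this happens exactly when $h^0<m$.

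Let $\Phi$ be the composite of the $\Phi_\tau$. It has the last property of the lemma. Over any field, it kills $\Aut_\chi$ unless $\ad\sigma\subset\ad\sigma_\chi$, that is, unless $\sigma_\chi\in\Xi$. In that case $\Aut_\chi$ is a scalar extension of some $\Aut_{\sigma'}$, by Lemma \ref{indep}. By Lemma \ref{gen}, $\Phi$ sends every $*$-extension from a quasi-compact open substack into $\cT$.

Objects of $\cT$ have cohomology in $\Ind\cN$. By Lemma \ref{exact} and the description of $i_*i^*$, finitely many functors $WH_{V,u}$ are jointly conservative on $\cT$. The functor $\Phi$ is given by a correspondence of finite type. So there is a quasi-compact open $j_0:\cB_0\to\cB$ such that these finitely many $WH_{V,u}\Phi F$ depend only on $j_0^*F$.

Thus $\Phi F=0$ whenever $j_0^*F=0$ and $F$ is a $*$-extension from a quasi-compact open substack. The second condition can be dropped, because the restriction of $\Phi F$ to any quasi-compact open substack depends only on the restriction of $F$ to a larger one. Hence $\Phi F=\Phi(j_{0*}j_0^*F)$ for all $F$. This object lies in $\cT$. By base change, it is a $*$-extension from a fixed $\cB_1$.
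\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Lemma \ref{avg}, every eigencomplex for $\sigma$ is a summand of an object of $\cT$. If $\sigma$ is not admissible, then $\Xi$ is empty, so the eigencomplex is zero. If $\sigma$ is admissible, then $\Aut_\sigma$ exists by Proposition \ref{conn} and Theorem \ref{A}. This proves (1).

Let $\sigma$ be admissible. Taking $\sigma$-components, we see that $\Aut_\sigma$ generates $\cC_\sigma$. So $i^*i_*\Aut_\sigma$ generates $\on{Eig}_\sigma$. All the twists of $\Aut_\sigma$ are isomorphic to it, so $\Aut_\sigma$ generates $\on{Eig}_\sigma$. In particular, all eigencomplexes have cohomology in $\Ind\cN$. By Lemma \ref{exact}, $\on{Eig}_\sigma$ inherits a t-structure. Eigensheaves with an ascending filtration by copies of $\Aut_\sigma$ are closed under subquotients, extensions and sums. So all eigensheaves are of this kind. Together with Lemma \ref{indep}, this proves (2).

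For (3), we first show that $\on{Ext}^*_{\on{Eig}_\sigma}(\Aut_\sigma,\Aut_\sigma)$ is finite-dimensional. Let $\sigma=\sigma_\chi$ with $\chi$ regular on $U$. Reduction to canonical form shows that
\[\bigoplus_iH^0(U,\Omega_U^{e_i})\to H^1(U,\ad\sigma)\]
is surjective. So, for large $d_x$, there is an affine subspace of $\Op^0_D$ through $\chi$ whose completion maps isomorphically to $\on{Spf}\hat R$. Restricting $\cD_0$ to it, we extend $\Aut_\sigma$ to a family of eigensheaves over $\on{Spf}\hat R$. Therefore $\Aut_\sigma\otimes(\bbC\otimes^L_{\hat R}\bbC)$, and hence $\Aut_\sigma$, is a direct summand of $i^*i_*\Aut_\sigma$.

By adjunction, the Ext groups in $\on{Eig}_\sigma$ are summands of those in $\Whit(D)$. By Lemma \ref{avg}, all objects of $\cT$ are $*$-extensions from $\cB_1$, so the latter groups can be computed on $\cB_1$. They are finite-dimensional in total, because $\Aut_\sigma$ is holonomic and the stabilizers are unipotent.

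Next we corepresent $W$. For the same reasons, the $\Aut_{\sigma'}$ and the holonomic complex $\Phi\delta_*$ are compact in $\cT$. So $\Phi\delta_*$ lies in the thick subcategory generated by the $\Aut_{\sigma'}$. Its Verdier dual $Q$ therefore lies in the thick subcategory generated by eigensheaves in $\cN$. Since $\dg$ is self-dual, $Q$ is, up to a shift, the value of the left adjoint of $\Phi$ on $\delta_!$. Let $Q_\sigma$ be its $\sigma$-component. Up to a shift, $i^*Q_\sigma$ corepresents $W\Phi$ on $\on{Eig}_\sigma$, and $W\Phi$ is a non-zero sum of shifts of $W$. So $W$ is corepresented by a summand $\cP$ of a shift of $i^*Q_\sigma$. This is a bounded complex whose cohomology objects are finite extensions of $\Aut_\sigma$.

Let $a\le b$ be the extreme degrees of $\cP$. Let $m\ge0$ be the top degree of $\on{Ext}^*_{\on{Eig}_\sigma}(\Aut_\sigma,\Aut_\sigma)$. Since $\Aut_\sigma$ is a quotient of $H^b\cP$, we have $\on{Ext}^{-b}(\cP,\Aut_\sigma)\ne0$. Since it is a subobject of $H^a\cP$, we have
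\[\on{Ext}^{m-a}(\cP,\Aut_\sigma)=\on{Ext}^m(H^a\cP,\Aut_\sigma)\twoheadrightarrow\on{Ext}^m(\Aut_\sigma,\Aut_\sigma)\ne0.\]
But $R\on{Hom}(\cP,\Aut_\sigma)=W(\Aut_\sigma)=\bbC$. So $a=b=m=0$ and $\cP\simeq\Aut_\sigma$. This is a compact generator with derived endomorphisms $\bbC$. Hence $W:\on{Eig}_\sigma\to\on{Vect}$ is an equivalence.

Finally, by the self-duality of $\QCoh(\cZ)$ (\cite[\S7]{AGKRRV}), $W$ lifts to a $\QCoh(\cZ)$-linear functor $\cC_\sigma\to\QCoh(\cZ)$. Its base change along $i$ is the equivalence just found. It commutes with $i_*$ and $i^*$. So it takes the compact generator $i_*\Aut_\sigma$ to the compact generator $i_*\cO$, and identifies their derived endomorphisms. Hence it is an equivalence.
\end{proof}

\end{document}
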